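\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,graphicx}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\dmax}{d_\star}
\newcommand{\Ot}{\tilde{O}}
\newcommand{\Boruvka}{Bor\r{u}vka}
\newcommand{\ang}[1]{\langle #1\rangle}
\newcommand{\TE}{\mathcal{E}}
\newcommand{\TW}{\mathcal{W}}
\newcommand{\TA}{\mathcal{A}}
\newcommand{\TB}{\mathcal{B}}

\title{Vertex-Failure Connectivity Oracles with\\ Quadratic Update Time for Any Number of Failures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a connectivity oracle that processes any batch of $d$ vertex failures in $O(d^2)$ time
and then answers queries in $O(d)$ time. These bounds are worst case and hide no logarithmic
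factors, either in $n$ or in $d$. The oracle needs no advance bound on $d$ and takes
$O(mn^\epsilon)$ space for any fixed $\epsilon>0$. Only its construction is randomized. Its answers
are always correct, and with high probability the time bounds hold for all failure sets at once.
Given a bound $\dmax\ge d$, the construction can be made deterministic, using
$O(\dmax mn^\epsilon)$ time and space.

We also show that the query time, which has stood at $O(d)$ since the first oracles for this
problem, drops to $O(d/\log d)$ in expectation if a polynomially small error probability is allowed.

The oracles rest on two facts. First, although $d$ failures can damage many subtrees of a
depth-first search tree, the connections lost with them are described by only $O(d)$ rank-one
matrices. Second, the components of the resulting graph can be found in quadratic time, without
multiplying these matrices out.
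\end{abstract}

\section{Introduction}

A \emph{vertex-failure connectivity oracle} is built from an undirected graph $G=(V,E)$ with $n$
vertices and $m\ge n/2$ edges, and possibly a bound $\dmax$ on the number of failures. An
\emph{update} specifies a set $D$ of $d\le\dmax$ failed vertices, replacing the previous set.
A \emph{query} asks whether two vertices are connected in $G-D$.
We work on a word RAM with $\Theta(\log n)$-bit words and measure space in words.
The notation $\Ot$ hides factors polylogarithmic in $n$.

\paragraph{Connectivity Under Vertex Failures.}
Duan and Pettie~\cite{DP20} gave a deterministic oracle with update time $O(d^3\log^3n)$ and space
$O(\dmax m\log n)$, and a Monte Carlo oracle with update time $\Ot(d^2)$ and space $\Ot(m)$ that
works for every $d$. Both have query time $O(d)$. Long and Saranurak~\cite{LS22} matched the latter
bounds deterministically. Long and Wang~\cite{LW24} and Bhattacharya, Farokhnejad, Saranurak, and
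Wang~\cite{BFSW26} sped up the construction. All of these oracles use the low degree hierarchy
of~\cite{DP20}. There, $d$ failures can create $\Omega(d\log n)$ fragments, and further logarithmic
factors are spent on reconnecting them.

A second line of work seeks update times that do not depend on $n$. Van den Brand and
Saranurak~\cite{BS19} obtained $O(d^\omega)$ update time and $O(d^2)$ query time in quadratic
space. Pilipczuk et al.~\cite{PSSTV22} introduced an approach through unbreakable decompositions.
Li, Long, Pidugu, Saranurak, and Wang~\cite{LLPSW26} refined it to get $O(\dmax)$ query time and
$O(\dmax^6)$ update time, in space near-linear in $n$ but exponential in $\dmax^2$.
They name quadratic update time together with linear query time as the ideal.

\begin{table}[t]
\centering
\renewcommand{\arraystretch}{1.25}
\resizebox{\textwidth}{!}{%
\begin{tabular}{|l|l|l|l|l|}
\hline
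 & Update & Query & Space & Preprocessing\\\hline
Duan \& Pettie~\cite{DP20} & $O(d^3\log^3n)$ & $O(d)$ & $O(\dmax m\log n)$ & $O(mn\log n)$\\
\quad Monte Carlo & $O(d^2\log^3n\log\log n)$ & $O(d)$ & $O(m\log^6n)$ & $O(mn\log n)$\\\hline
v.d.~Brand \& Saranurak~\cite{BS19}, Monte Carlo & $O(d^\omega)$ & $O(d^2)$ & $O(n^2)$ & $O(n^\omega)$\\\hline
Long \& Saranurak~\cite{LS22} & $d^2n^{o(1)}$ & $O(d)$ & $O(m\log^*n)$ & $m^{1+o(1)}+\Ot(\dmax m)$\\\hline
Kosinas~\cite{Kos23} & $O(d^4\log n)$ & $O(d)$ & $O(\dmax m\log n)$ & $O(\dmax m\log n)$\\\hline
Li et al.~\cite{LLPSW26} & $O(\dmax^4)$ & $O(\dmax^3)$ & $\Ot(\dmax^2n)$ & $\dmax^{O(\dmax^2)}\Ot(m)$\\
 & $O(\dmax^6)$ & $O(\dmax)$ & $2^{O(\dmax^2)}\Ot(n)$ & $\dmax^{O(\dmax^2)}\Ot(m)$\\\hline
Bhattacharya et al.~\cite{BFSW26} & $O(d^2\log^3n\log^4(d\log n))$ & $O(d)$ & $O(m\log^3n)$ & $O(\dmax m\log^3n)$\\\hline\hline
{\bf New}, deterministic & $O(d^2)$ & $O(d)$ & $O(\dmax mn^\epsilon)$ & $O(\dmax mn^\epsilon)$\\
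{\bf New}, Las Vegas & $O(d^2)$ & $O(d)$ & $O(mn^\epsilon)$ & $O(\dmax mn^\epsilon)$\\
{\bf New}, Las Vegas & $O(d^2(\log n/\log\log n)^2)$ & $O(d)$ & $\Ot(m)$ & $\Ot(\dmax m)$\\
{\bf New}, Monte Carlo & $O(d^2)$ & $O(d/\log d)$ exp. & $O(mn^\epsilon)$ & $O(\dmax mn^\epsilon)$\\\hline
\end{tabular}}
\caption{\label{tab:prior}Vertex-failure connectivity oracles. Unmarked rows are deterministic, and
$\epsilon>0$ is any constant. After $O(m)$ additional preprocessing~\cite{NI92}, $m$ may be replaced
by $\min\{m,(\dmax+1)n\}$ throughout.}
\end{table}

\paragraph{New Results.}
We attain these two time bounds over the whole range of $d$.

\begin{theorem}\label{thm:main}
Let $1\le\dmax\le n$ and $1\le r\le\log n$ be integers. Each of the following oracles is built in
$\Ot(\dmax mn^{5/r})$ time, processes $d\le\dmax$ vertex failures in $O(r^2d^2)$ time, and answers
queries in $O(d)$ time.
\begin{enumerate}
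\item A deterministic oracle of size $\Ot(\dmax mn^{5/r})$.
\item An oracle of size $\Ot(mn^{5/r})$ whose construction is randomized. Its updates and queries
are deterministic and always correct. With high probability over the construction, the bound on
the update time holds for every failure set simultaneously.
\end{enumerate}
\end{theorem}

With $r=\lceil6/\epsilon\rceil$ and $\dmax=n$, part~2 gives update time $O(d^2)$, query time $O(d)$,
and space $O(mn^\epsilon)$, with no restriction on $d$. To our knowledge, update time $O(d^2)$ with
query time $O(d)$ was not known for any polynomial amount of space and preprocessing.
With $r=\lceil\log n/\log\log n\rceil$ the space is $\Ot(m)$, and the update time is still below that
of every earlier $\Ot(m)$-space oracle in Table~\ref{tab:prior}. The query time can be lowered too.

\begin{theorem}\label{thm:query}
Either oracle of Theorem~\ref{thm:main} can be augmented, within the same bounds, to answer queries
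in $O(d/\log d)$ expected time for $d\ge2$. Each answer is correct with high probability. These two
guarantees assume that the failures and queries do not depend on the random choices.
\end{theorem}

We do not obtain $O(d^2)$ update time and $\Ot(m)$ space simultaneously, and we do not derandomize
part~2 of Theorem~\ref{thm:main}. Both questions are discussed in Section~\ref{sect:conclusion}.

\paragraph{Lower Bounds.}
Any oracle needs $\Omega(\min\{m,\dmax n\})$ bits~\cite{DP20}. The known time lower bounds are
conditional. If the OMv conjecture holds and preprocessing is polynomial, then an update and a query
together take $d^{2-o(1)}$ time~\cite{LS22}, and a query takes $d^{1-o(1)}$ time whenever the update
time is polynomial in $dn^{o(1)}$~\cite{HKNS15}. Our exponents match these bounds. None of our
results relies on the conjecture.

\paragraph{Related Work.}
Several of our ingredients are borrowed. Kosinas~\cite{Kos23} showed that a depth-first search tree
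can replace the low degree hierarchy. Our core and hanging trees, and our basic query algorithm,
follow his. Duan and Pettie~\cite{DP20} represented a connected subgraph by a complete bipartite
graph $A\times B$ on its neighbors, and saved space by letting subgraphs \emph{own} vertex pairs.
Section~\ref{sect:LV} is a variant of their scheme. Long and Saranurak~\cite{LS22} counted such
edges, subtracted the invalid products, and ran \Boruvka's algorithm with binary search on the
counts. The main additions here are Lemma~\ref{lem:constant}, which reduces the number of products
to be subtracted to $O(d)$; Theorem~\ref{thm:product}, which removes the cost of the binary search;
and a choice of $B$-sets that is compatible with both and whose space does not grow with $\dmax$.

\subsection{Organization}

Section~\ref{sect:dfs} analyzes the effect of failures on a depth-first search tree.
Section~\ref{sect:product} solves the matrix problem to which an update is reduced.
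Sections~\ref{sect:stock} and~\ref{sect:ops} give the deterministic oracle, and
Section~\ref{sect:LV} removes the factor $\dmax$ from its space.
Section~\ref{sect:query} proves Theorem~\ref{thm:query}.

\section{The Depth-First Search Structure}\label{sect:dfs}

We assume that $G$ is connected. If it is not, add a vertex adjacent to all others, include it in
every failure set, and increase $\dmax$ by one. We use two standard tools. Least common ancestor
and level ancestor queries take $O(1)$ time after linear preprocessing~\cite{BF00,BF04}. A static
dictionary on $k$ keys of $O(\log n)$ bits, with size $O(k)$ and $O(1)$ worst case lookup time, can
be built deterministically in $\Ot(k)$ time~\cite{HMP01}.

Fix a depth-first search tree $T$ and identify the vertices with their preorder numbers
$0,\ldots,n-1$. The set $T_v$ of descendants of $v$ is then an interval. (A vertex is its own
ancestor and descendant.) Let $A(v)$ be the set of vertices outside $T_v$ that have a neighbor in
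$T_v$. Every edge joins an ancestor to a descendant, so $A(v)$ consists of proper ancestors of $v$.

As in~\cite{ST83}, each internal vertex declares one child with a largest subtree \emph{heavy} and
its other children \emph{light}. Let $L$ be the set of light vertices. Every vertex has at most
$\log n$ light ancestors. An edge contributes its upper endpoint to $A(c)$ only if $c$ is an
ancestor of its lower endpoint. Hence
\begin{equation}\label{eq:total}
\sum_{c\in L}|A(c)|\le m\log n,
\end{equation}
and we can compute and store the lists $A(c)$, $c\in L$, in $\Ot(m)$ time.

Now fix a set $D$ of $d\ge1$ failed vertices. The other vertices are \emph{alive}.

\begin{definition}
A vertex $v$ is \emph{affected} if $T_v\cap D\ne\emptyset$. A component of $T-D$ is a
\emph{hanging tree} if its top vertex $c$ is light and unaffected, in which case it equals $T_c$.
The other components are \emph{core trees}, and their union is the \emph{core}.
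A \emph{class} is a connected component of the subgraph of $G$ induced by the core.
\end{definition}

\begin{lemma}\label{lem:core}
The core is a disjoint union of at most $3d+1$ intervals, each inside one core tree.
It contains every alive affected vertex, and hence every alive vertex of $A(c)$ when $T_c$ is a
hanging tree.
\end{lemma}

\begin{proof}
The top of a core tree is the root, or the heavy child of a failed vertex, or affected. In the last
case the tree contains the parent of some failed vertex. So there are at most $2d+1$ core trees.
The core tree with top $u$ is $T_u$ minus the intervals $T_v$ of the failed vertices $v$ whose
parents lie in that tree. Each failed vertex thus adds at most one interval.

Ancestors of affected vertices are affected, so the component of an alive affected vertex has an
affected top. If $T_c$ is hanging, the parent of $c$ has failed, so all of $A(c)$ is affected.
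\end{proof}

Let $D^+$ be the closure of $D$ under least common ancestors, so $|D^+|<2d$. Assign each affected
vertex $x$ to the least common ancestor of $D\cap T_x$, which lies in $D^+$. The vertices assigned
to $v\in D^+$ form a path going up from $v$. Split this path into $\{v\}$ and the remainder, if
there is one, and call the parts \emph{segments}. The affected vertices are thereby partitioned into
fewer than $4d$ segments. A segment may be long, but the sets $A(c)$ along it can differ only in
failed vertices and within one class.

\begin{lemma}\label{lem:constant}
Let $\sigma$ be a segment with more than one vertex. Then $\sigma$ lies in a single class
$Z_\sigma$, and the set $A(c)-(D\cup Z_\sigma)$ is the same for all $c\in\sigma$.
\end{lemma}

\begin{proof}
Suppose $\sigma$ is assigned to $v$ and has top $u$. Since $D\cap T_u\subseteq T_v$, the set
$T_u-T_v$ has no failed vertex. It is connected in $T$ and contains $\sigma$, so by
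Lemma~\ref{lem:core} it lies in one core tree. Let $Z_\sigma$ be the class of that tree.

Take $c,c'\in\sigma$ with $c$ above $c'$, and an alive vertex $x$. If $x\in A(c')-A(c)$, then $x$
is an ancestor of $c'$ inside $T_c$, so $x\in\sigma\subseteq Z_\sigma$. If $x\in A(c)-A(c')$, then
$x$ has a neighbor in $T_c-T_{c'}\subseteq Z_\sigma$. Being an ancestor of $c$, the vertex $x$ is
affected and so belongs to the core. Hence $x\in Z_\sigma$.
\end{proof}

For a one-vertex segment we let $Z_\sigma$ be an arbitrary class. The last assertion of the lemma
then holds trivially.

\section{Connectivity in a Graph Given by a Matrix Product}\label{sect:product}

An update will produce a weighted graph on the classes whose adjacency matrix has the form
$U-XY^\top$, with all dimensions $O(rd)$. We cannot afford to compute the product. The following
theorem shows that if $X$ has small entries, the components can be found in the time it takes to
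read the three matrices. The sparse summand $X''$ is needed only in Section~\ref{sect:LV}.

\begin{theorem}\label{thm:product}
Let $2\le N\le n^{O(1)}$ and $k,\rho\le N$. Let $U$ be a $k\times k$ matrix and $X,Y$ be
$k\times\rho$ matrices of $O(\log n)$-bit integers, such that $\Gamma=U-XY^\top$ is symmetric and
is nonnegative off the diagonal. Suppose $X=X'+X''$, where
\begin{enumerate}
\item row $i$ of $X'$ has entries in $\{0,\ldots,w_i\}$, for integers $w_i\ge1$ with
$\sum_iw_i\le N$, and
\item $X''$ is given as a list of $s$ nonzero entries.
\end{enumerate}
Then the connected components of the graph with edge set $\{\{i,j\}: i\ne j,\ \Gamma_{ij}>0\}$ can
be found deterministically in $O(N^2+s\log^2N)$ time.
\end{theorem}

\begin{proof}
We run \Boruvka's algorithm. Let $k$ denote the current number of rows. A round first resets the
diagonal of $U$ so that $\Gamma$ has zero diagonal. It then finds a positive entry in every nonzero
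row of $\Gamma$, as described below. Zero rows are finished components and are discarded, along
with their columns. The edges found are contracted by adding the corresponding rows of $X',X'',Y$,
the weights $w_i$, and the rows and columns of $U$. This preserves the hypotheses and at least
halves $k$. Apart from the search for positive entries, a round takes $O(kN+s)$ time.

\paragraph{The search.}
Build a balanced binary tree over the $k$ columns of $\Gamma$, and identify each node $J$ with its
set of columns. Writing $Y_j$ for row $j$ of $Y$, compute all the sums $Y_J=\sum_{j\in J}Y_j$ and
$U_{iJ}=\sum_{j\in J}U_{ij}$ in $O(kN)$ time. Then
\begin{equation}\label{eq:test}
\sum_{j\in J}\Gamma_{ij}=U_{iJ}-\ang{X'_i,Y_J}-\ang{X''_i,Y_J}.
\end{equation}
Evaluating this at the root, in $O(kN+s)$ time, identifies the nonzero rows. These rows descend
the tree together. A row moves to the left child if its sum there is positive, and otherwise to the
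right child, so it ends at a positive entry. The last term of~\eqref{eq:test} costs $O(s)$ per
level, which is $O(s\log^2N)$ over all rounds. It remains to evaluate the middle term.

\paragraph{Batched inner products.}
Write row $i$ of $X'$ in binary, as a combination of $1+\lfloor\log w_i\rfloor$ zero-one vectors,
which we call its \emph{slices}. By concavity the total number of slices is
$p\le k\log(2N/k)$. Let $t=\lceil\frac13\log N\rceil$, so $t4^t=O(N)$. A node $J$ receives the
$p_J$ slices of the rows that reach it, as a $p_J\times\rho$ bit matrix. Each column of this matrix
is packed into $\lceil p_J/t\rceil$ fields of $t$ bits. At the root this layout is built in $O(pN)$
time.

Let $J_0$ be the left child of $J$. We multiply $t$ consecutive slices by $Y_{J_0}$ at once, by the
mailman method~\cite{LZ09}. Create a bucket for each $t$-bit pattern, and add each coordinate of
$Y_{J_0}$ to the bucket named by the field in that column. The inner product for the $h$th slice is
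the sum of the buckets whose $h$th bit is set. This takes $O(\rho+t2^t)=O(N)$ time for all $t$
slices. Combining the slices of each row gives~\eqref{eq:test}, and so determines where the row goes.

The bit matrix must now be divided between the two children. For each group of $t$ slices, form the
$t$-bit mask of those that go left. A table indexed by a field and a mask returns the selected bits
and the unselected bits, each packed contiguously, with their lengths. We append these to the
corresponding columns of the two children, in $O(1)$ time per field. The table is built once, in
$O(t4^t)$ time.

\paragraph{Total time.}
Node $J$ costs $O(N(1+p_J/t))$. There are $O(k)$ nodes and $O(t)$ levels, and the values $p_J$ on a
level sum to at most $p$. As $p\ge k$, a round costs $O(Np)$. Round $i=0,1,\ldots$ has
$k\le N/2^i$, and $x\log(4N/x)$ is increasing on $(0,N]$, so in that round $p\le(i+2)N/2^i$.
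The sum over all rounds is $O(N^2)$.
\end{proof}

\section{Stocking the Search Tree}\label{sect:stock}

While a light vertex $c$ is unaffected, $T_c$ connects all alive vertices of $A(c)$. We record this
by the \emph{artificial edges} $A(c)\times B(c)$, for a suitable set $B(c)\subseteq A(c)$.
From now on $q$ is the least power of two with $q\ge n^{1/r}$.

\subsection{Choosing the $B$-sets}

Lemma~\ref{lem:constant} controls how $A(c)$ varies along a segment. To get the same control over
$B(c)$, we cut all the $B$-sets out of a few global sets.

\begin{lemma}\label{lem:Bsets}
In $\Ot(m)$ deterministic time we can find sets $V_0,\ldots,V_r\subseteq V$ and a \emph{type}
$j(c)\in\{0,\ldots,r\}$ for each $c\in L$, such that the sets $B(c)=A(c)\cap V_{j(c)}$ satisfy:
\begin{enumerate}
\item For each $c\in L$, either $B(c)=A(c)$ or $|B(c)|>\dmax$.
\item $\sum_{c\in L}|A(c)||B(c)|=\Ot(q\dmax m)$.
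\end{enumerate}
\end{lemma}

\begin{proof}
Let $V_0=V$, and give $c$ type $0$ if $|A(c)|<2\dmax$. By~\eqref{eq:total} these vertices
contribute $\Ot(\dmax m)$ to the sum. For $1\le j\le r$ let $s_j=2\dmax q^{j-1}$, and give $c$ type
$j$ if $s_j\le|A(c)|<qs_j$. Every light vertex gets a type, since $q^r\ge n$.

Fix $j\ge1$ and let $c$ range over the vertices of type $j$. We build $V_j$ by the greedy multicover
algorithm (cf.~\cite{Dob82}). The \emph{price} of a vertex $x$ is $\sum_{c:\,x\in A(c)}|A(c)|$.
Thus the total price of $V_j$ is $\sum_c|A(c)||B(c)|$, and that of $V$ is
$\Phi=\sum_c|A(c)|^2\le qs_j\sum_c|A(c)|$. Call $c$ \emph{unsatisfied} while
$|A(c)\cap V_j|\le\dmax$, and let $R$ be the sum of $\dmax+1-|A(c)\cap V_j|$ over unsatisfied $c$.
The \emph{gain} $g(x)$ of $x\notin V_j$ is the number of unsatisfied $c$ with $x\in A(c)$.
While $R>0$, add to $V_j$ a vertex of positive gain that minimizes the ratio of price to gain.
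Adding $x$ lowers $R$ by $g(x)$.

At least $R/(2\dmax)$ vertices $c$ are unsatisfied, and each has at least $s_j/2$ elements of $A(c)$
outside $V_j$. So the gains sum to at least $Rs_j/(4\dmax)$, and the chosen $x$ has price at most
$(4\dmax\Phi/s_j)\cdot g(x)/R$. Over the whole run the ratios $g(x)/R$ sum to $O(\log n)$, by
comparison with the harmonic series. Hence $V_j$ has price $O(q\dmax\log n\sum_c|A(c)|)$, and part~2
follows from~\eqref{eq:total}. Each $c$ changes the gains only once, when it becomes satisfied, so a
heap gives the stated running time.
\end{proof}

\subsection{The Block Tables}

We use a multilevel family of intervals in the style of Bentley and Maurer~\cite{BM80}.
For $0\le i\le r$, a \emph{level-$i$ cell} is a set of the form $V\cap[hq^i,(h+1)q^i)$ with $h$ an
integer. A \emph{block} is a union of consecutive level-$i$ cells inside one level-$(i+1)$ cell.
Each vertex lies in at most $rq^2$ blocks. By rounding its endpoints inward one level at a time, any
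interval can be split in $O(r)$ time into at most $2r$ blocks. It is therefore also a union of at
most $2rq$ cells.

For $c\in L$ and a block $P$, let $a_c(P)$ be $1$ if $A(c)\cap P\ne\emptyset$ and $0$ otherwise.
Define $b_c(P)$ in the same way from $B(c)$. We store four tables, whose arguments are blocks $P,Q$
and a vertex $u$.

\begin{description}
\item[$\TE(P,Q)$:] Whether some edge of $G$ joins $P$ to $Q$.
\item[$\TW(P,Q)$:] The number $\sum_{c\in L}a_c(P)b_c(Q)$.
\item[$\TA(P,u)$:] The bit string $a_{c_1}(P)\,a_{c_2}(P)\cdots$, where $c_1,c_2,\ldots$ are the
light ancestors of $u$, from the root down. It has at most $\log n$ bits.
\item[$\TB(P,u)$:] The same string with $b$ in place of $a$.
\end{description}

\begin{lemma}\label{lem:tables}
Let $B(c)\subseteq A(c)$ be arbitrary sets, and let $\pi$ be the number of distinct pairs in
$\bigcup_{c\in L}A(c)\times B(c)$. The tables take $\Ot(q^4(m+\pi))$ space and can be built in
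$\Ot(q^4(m+\sum_c|A(c)||B(c)|))$ time. A lookup takes $O(1)$ time in $\TE$ and $\TW$, and $O(r)$
time in $\TA$ and $\TB$.
\end{lemma}

\begin{proof}
Keep the nonzero entries of $\TE$ and $\TW$ in dictionaries. Each is witnessed by an edge or by one
of the $\pi$ pairs, and each witness accounts for $O(r^2q^4)$ entries. To build $\TW$, enumerate for
each $c$ the blocks that meet $A(c)$ against those that meet $B(c)$.

A light vertex $c$ has the same position in the ancestor list of every $u\in T_c$. For each $c$ and
$P$ with $a_c(P)=1$, split $T_c$ into at most $2rq$ cells. For each such cell $I$, set the bit in
the position of $c$ in a dictionary entry with key $(P,I)$. By~\eqref{eq:total} there are
$\Ot(q^3m)$ entries. The string $\TA(P,u)$ is the bitwise OR of the entries $(P,I)$ over the $r+1$
cells $I$ containing $u$. The table $\TB$ is handled in the same way.
\end{proof}

Each vertex also stores its list of light ancestors and, for each type, a bit mask marking the
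ancestors of that type. A table of size $O(n)$ gives the number of ones in a string of $\log n$ bits.
With the $B$-sets of Lemma~\ref{lem:Bsets}, the total space and construction time are
$\Ot(q^5\dmax m)=\Ot(\dmax mn^{5/r})$.

\section{Recovering From a Batch of Failures}\label{sect:ops}

\subsection{The Update Algorithm}\label{sect:update}

The update determines which classes are connected in $G-D$. Let $N$ be a sufficiently large
constant multiple of $rd$. Each step below takes $O(N^2)$ time.

\paragraph{Step 1.}
Mark the vertices of $D$ in an array. (A mark is a pointer into the current list $D$, so stale marks
are recognized and need not be erased.) Using ancestor queries, compute the segments and the sorted
list of core intervals from Lemma~\ref{lem:core}. The endpoints of the intervals $T_v$, $v\in D$,
cut $V$ into $O(d)$ ranges. For each range record the lowest failed ancestor of its vertices, if
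any. All this takes $O(d^2)$ time. If the core is empty, stop.

\paragraph{Step 2.}
Split the core intervals into at most $N$ \emph{active} blocks. Join two active blocks if they lie
in the same core tree or if $\TE$ reports an edge between them. The components of the resulting
graph are the classes.

\paragraph{Step 3.}
For a class $Z$, let $a_c(Z)$ be the sum of $a_c(P)$ over the active blocks $P\subseteq Z$, and
define $b_c(Z)$ likewise. We regard $a_c$ and $b_c$ as column vectors indexed by classes. Define
\[
W=\sum_{c\in L}a_cb_c^\top,\qquad
M=\sum_{c\in L\text{ unaffected}}a_cb_c^\top.
\]
We compute $W$ by summing $\TW(P,Q)$ over pairs of active blocks. Our goal is to represent
$M+M^\top$ in the form required by Theorem~\ref{thm:product}, so the affected terms must be
subtracted from $W$.

Group the affected light vertices by segment and type. There are $O(rd)$ groups. Let $C$ be a
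nonempty group in segment $\sigma$, and let $e$ be the unit vector of the class $Z_\sigma$.
For an active block $P$ outside $Z_\sigma$, Lemma~\ref{lem:constant} says that $A(c)\cap P$ is the
same for all $c\in C$. So is $B(c)\cap P$, because the members of $C$ have the same type. Therefore
\[
a_c=\bar a+\alpha_ce\quad\text{and}\quad b_c=\bar b+\beta_ce\qquad(c\in C),
\]
where $\bar a$ and $\bar b$ vanish at $Z_\sigma$ and do not depend on $c$.
With $\alpha=\sum_{c\in C}\alpha_c$ and $\beta=\sum_{c\in C}\beta_c$,
\begin{equation}\label{eq:group}
\sum_{c\in C}a_cb_c^\top
=|C|\,\bar a\bar b^\top+\beta\,\bar ae^\top+\alpha\,e\bar b^\top
+\Big(\sum_{c\in C}\alpha_c\beta_c\Big)ee^\top.
\end{equation}
The last term is diagonal and can be ignored.

To evaluate the other terms, fetch $\TA(P,u)$ and $\TB(P,u)$ for every active block $P$ and the
lowest vertex $u$ of every segment. This takes $O(N\cdot d\cdot r)=O(N^2)$ time. The light vertices
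of $\sigma$ form a suffix of the ancestor list of $u$, so the mask of $C$ is obtained from a type
mask in $O(1)$ time. Masking and counting ones gives $|C|$, $\sum_{c\in C}a_c(P)$, and
$\sum_{c\in C}b_c(P)$ in $O(1)$ time per block. Summing by class gives the vectors
$|C|\bar a+\alpha e$ and $|C|\bar b+\beta e$, and hence $\bar a,\bar b,\alpha,\beta$, in $O(N)$ time
per group.

Start with $U=W+W^\top$. For each group, subtract from $U$ the second and third terms
of~\eqref{eq:group} and their transposes. These occupy one row and one column, so this takes $O(N)$
time. Then append the columns $\bar a,\bar b$ to $X$ and the columns $|C|\bar b,|C|\bar a$ to $Y$.
At the end, $U-XY^\top$ agrees with $M+M^\top$ off the diagonal.

\paragraph{Step 4.}
The matrix $M+M^\top$ is symmetric and nonnegative. The entries in row $Z$ of $X$ are at most the
number of active blocks in $Z$, and these numbers sum to at most $N$. Apply
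Theorem~\ref{thm:product} with $X''=0$, and label each core interval with the component of its class.

\begin{lemma}\label{lem:correct}
Two core vertices receive the same label if and only if they are connected in $G-D$.
\end{lemma}

\begin{proof}
Each class is connected in $G-D$. If $M(Z,Z')>0$, then some subtree $T_c$ without failures has
neighbors in both $Z$ and $Z'$. So vertices with equal labels are connected.

Conversely, consider a path in $G-D$ between two core vertices. An edge of the path inside the core
stays within a class. By Lemma~\ref{lem:core}, each maximal stretch outside the core lies in one
hanging tree $T_c$, and is preceded and followed by core vertices $x,x'\in A(c)-D$. By
Lemma~\ref{lem:Bsets}(1) there is a vertex $y\in B(c)-D$, and it too is in the core. If $Z,Z',Z''$
are the classes of $x,x',y$, then $c$ contributes positively to $M(Z,Z'')$ and to $M(Z',Z'')$.
Hence $x$ and $x'$ both have the label of $y$.
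\end{proof}

\subsection{The Query Algorithm}\label{sect:answer}

For each of the two alive query vertices we compute a name for its component, and compare the names.
Let $u$ be one of them.

\paragraph{Step 1.}
Search for $u$ among the core intervals. If it is found, return its label. Otherwise $u$ lies in a
hanging tree $T_c$. Find the lowest failed ancestor of $u$ by binary search over the ranges, and
obtain its child $c$ by a level ancestor query. This takes $O(1+\log d)$ time.

\paragraph{Step 2.}
Scan $A(c)$ for an alive vertex, inspecting at most $d+1$ entries. If there is none, then $T_c$ is
a component of $G-D$, and we return the name ``$T_c$.'' Otherwise the vertex found is connected to
$u$ and lies in the core, and we return its label.

\medskip
By Lemma~\ref{lem:correct} the answer is correct. This proves part~1 of Theorem~\ref{thm:main}.

\section{A Las Vegas Connectivity Oracle}\label{sect:LV}

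The space in Lemma~\ref{lem:tables} depends only on the number of \emph{distinct} artificial edges.
We therefore let $c$ keep its $B$-set if this creates few new edges, and give it a very small random
$B$-set otherwise. A small $B$-set may fail completely, and we must bound the cost of repairing all
those that do.

Batches with $d<\log^4n$ are passed to a separate deterministic oracle with failure bound
$\min\{\dmax,\lceil\log^4n\rceil\}$, whose size is $\Ot(q^5m)$. For the rest of this section,
$d\ge\log^4n$.

\subsection{Thinning the $B$-sets}

Let $K=\lceil(\gamma+3)\log n\rceil$, where $n^{-\gamma}$ is the permitted failure probability and
$\gamma\ge1$ is a constant. Start from the sets of Lemma~\ref{lem:Bsets}, with all vertex pairs
unowned, and process the light vertices in any order. At the turn of $c$, let $F$ be the set of
unowned pairs $\{x,y\}$ with $x\in A(c)$, $y\in B(c)$, and $x\ne y$.
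\begin{itemize}
\item If $|F|\le K|A(c)|$, then $c$ becomes the owner of all of $F$, and keeps its type and $B$-set.
\item Otherwise $c$ becomes the owner of the lexicographically first $K|A(c)|$ pairs of $F$, and
gets the new type \emph{sampled}. It chooses $K$ distinct pairs uniformly at random among those it
owns, and $B(c)$ is replaced by the set of their endpoints.
\end{itemize}
Ownership does not depend on the random choices, and these are independent for different $c$.
We store a dictionary that maps each chosen pair to its owner.

Every artificial edge $(x,y)$, $x\ne y$, of an unsampled vertex is an owned pair. Each $c$ owns at
most $K|A(c)|$ pairs, and a sampled $c$ has at most $2K|A(c)|$ artificial edges. So
$\pi=\Ot(m)$ by~\eqref{eq:total}. The tables of Lemma~\ref{lem:tables} now take $\Ot(q^4m)$ space,
and the construction time remains $\Ot(q^5\dmax m)$.

Call a sampled vertex $c$ \emph{exposed} by $D$ if $B(c)\subseteq D$.

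\begin{lemma}\label{lem:exposed}
With probability at least $1-n^{-\gamma}$, the following holds for every nonempty $D\subseteq V$.
After fewer than $|D|$ exposed vertices are set aside, the remaining exposed vertices $c$ satisfy
$\sum_c|A(c)|\le|D|^2/K$.
\end{lemma}

\begin{proof}
Fix $D$ with $|D|=d$. Call a sampled $c$ \emph{covered} if at least half of the pairs it owns lie
inside $D$. No pair has two owners, so the covered vertices satisfy
$\sum_cK|A(c)|/2\le\binom d2$. This gives the required sum, and we set aside the exposed vertices
that are not covered.

An uncovered vertex is exposed with probability at most $2^{-K}$, independently of the others.
So the probability that $d$ or more of them are exposed is at most $n^d2^{-Kd}$. There are at most
$n^d$ sets of size $d$, and $\sum_{d\ge1}n^{2d}2^{-Kd}\le n^{-\gamma}$.
\end{proof}

\subsection{Changes to the Update Algorithm}

Two changes to Section~\ref{sect:update} are needed.

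\paragraph{Sampled groups in Steps 3 and 4.}
Let $C$ be the group of sampled vertices in a segment $\sigma$. We still have
$a_c=\bar a+\alpha_ce$, and $\bar a$ is computed as before. The vectors $b_c$ are now unrelated to
one another, but they are sparse. We replace~\eqref{eq:group} by
\[
\sum_{c\in C}a_cb_c^\top=\bar ay^\top+ez^\top,
\qquad\text{where } y=\sum_{c\in C}b_c\text{ and }z=\sum_{c\in C}\alpha_cb_c.
\]
Each $b_c$ is found by locating the at most $2K$ vertices of $B(c)$ among the active blocks, by
binary search. There are at most $d\log n$ affected light vertices, so this takes $O(d\log^3n)$ time
over all groups.

The numbers $\alpha_c$ are column sums of the strings $\TA(P,u)$, taken over the active blocks
$P\subseteq Z_\sigma$. We get all of them by carry-save addition. Give each string weight $1$.
While three strings have equal weight, replace them by their bitwise XOR, with that weight, and
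their bitwise majority, with twice that weight. This preserves the weighted column sums and removes
one string. After $O(N)$ operations only $O(\log N)$ strings remain, and each $\alpha_c$ is read off
in $O(\log N)$ time.

Subtract $ez^\top+ze^\top$ from $U$. Append the columns $\bar a,y$ to $X$ and the columns $y,\bar a$
to $Y$. In Step~4 the columns $y$ of $X$ are assigned to $X''$, which has
$s\le2Kd\log n=O(d\log^2n)$ nonzero entries. The additional time, including the term $s\log^2N$ of
Theorem~\ref{thm:product}, is $O(N^2+d\log^4n)=O(N^2)$.

\paragraph{Step 5.}
Look up all $\binom d2$ pairs of failed vertices in the dictionary of chosen pairs, and count the
hits for each owner. The exposed vertices are those with $K$ hits. For each exposed $c$, test by
binary search in $D$ whether $c$ is affected. If it is not, list the classes that meet $A(c)$ and
link them by a path. The classes are listed either by a binary search for each element of $A(c)$ or
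by reading $\TA(P,c)$ for each active block $P$, whichever is cheaper. So $c$ costs
$O(\min\{|A(c)|\log n,\ rN\})$ time. Finally, merge the components from Step~4 along the new links
by a graph search, and relabel the core intervals.

In the event of Lemma~\ref{lem:exposed}, Step~5 takes
$O(d^2+d\cdot rN+(d^2/K)\log n)=O(N^2)$ time for every $D$.

\medskip
Lemma~\ref{lem:correct} remains true for every outcome of the random choices. The links of Step~5
pass through subtrees without failures, so they are sound. In the converse direction, the proof used
only that $B(c)\not\subseteq D$ for the hanging tree $T_c$ in question. This can now be false only
if $c$ is exposed, and then Step~5 links the classes of $x$ and $x'$. The query algorithm is
unchanged. This proves part~2 of Theorem~\ref{thm:main}.

\section{Improving the Query Time}\label{sect:query}

The only part of a query that takes more than $O(\log d)$ time is the scan for an alive vertex in
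$A(c)$. We replace it by a test of fingerprints that the update has arranged to vanish on $D$.
They are arranged by the random graph method used in perfect hashing and Bloomier
filters~\cite{CHM92,CKRT04}, and evaluated by Four Russians tabulation~\cite{ADKF70}.

\begin{proof}[Proof of Theorem~\ref{thm:query}]
We build one structure for each $k=2^t$ with $2\le k\le2n$, and use it when $k/2<d\le k$.
Lists with $|A(c)|<k/t$ are scanned as before. For the other lists, let $A'(c)$ consist of the first
$\min\{|A(c)|,k+1\}$ elements. It contains an alive vertex if and only if $A(c)$ does.

\paragraph{The Construction.}
Take $t$ \emph{bins}, each with $s=\lceil4k/t\rceil$ \emph{slots}. Independently and uniformly, each
vertex $x$ picks a bin, two slots $h(x),h'(x)$ in that bin, and a $K$-bit string $f(x)$, where $K$
is as in Section~\ref{sect:LV}. Let $A_i(c)$ be the part of $A'(c)$ in bin $i$. We store its list
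of elements, the XOR of their strings $f(x)$, and the $s$-bit vector marking the slots that they
pick an odd number of times. We also store a dictionary for $A'(c)$. This takes $O(|A(c)|)$ words
for each $c$, so the space and construction time are $\Ot(m)$ over all $c$ and $k$.

\paragraph{Updates.}
Form a multigraph on the slots with an edge $\{h(x),h'(x)\}$ for each $x\in D$. Choose a spanning
forest, and let $D'\subseteq D$ correspond to the edges outside it. By traversing the forest, assign
$K$-bit values $p(\cdot)$ to the slots, with value zero at the roots, so that
\[
\delta(x)=f(x)\oplus p(h(x))\oplus p(h'(x))
\]
is zero for all $x\in D-D'$. The values $p$ do not depend on $f$ outside $D$. Hence, given the bins
and slots, the strings $\delta(x)$ for alive $x$ are independent and uniform. Cut each bin into runs
of at most $t$ slots, and tabulate the XOR of $p$ over every subset of every run. There are $O(k/t)$
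runs, so this takes $O(2^tk/t)=O(d^2)$ time.

\paragraph{Queries.}
The stored data and the tables give $\bigoplus_{x\in A_i(c)}\delta(x)$ in $O(1+s/t)$ time for each
bin $i$, which is $O(k/t)$ in total. Test each $x\in D'$ for membership in $A'(c)$, and cancel its
contribution if it is present. We now know $\Delta_i=\bigoplus_{x\in A_i(c)-D}\delta(x)$ for every
$i$. If all $\Delta_i$ are zero, declare that $A(c)\subseteq D$. When $A(c)$ has an alive vertex,
this happens with probability at most $2^{-K}$. Otherwise scan a list $A_i(c)$ with $\Delta_i\ne0$,
which must contain an alive vertex.

It remains to bound the scan and $|D'|$. The scan skips at most $\max_id_i$ vertices, where $d_i$ is
the number of failed vertices in bin $i$. Each $d_i$ has mean at most $k/t$, and their variances sum
to at most $k$. Hence $\mathbb{E}[\max_id_i]\le k/t+\sqrt k=O(k/t)$. The size of $D'$ is at most the
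number of cycles in the multigraph, counting loops and pairs of parallel edges. A given sequence of
$\ell$ distinct edges, each with a given orientation, forms a closed walk with probability
$t^{1-\ell}s^{-\ell}$. So $\mathbb{E}|D'|\le t\sum_{\ell\ge1}(2k/(ts))^\ell\le t$.
The expected query time is $O(k/t+t)=O(d/\log d)$.
\end{proof}

\section{Conclusions}\label{sect:conclusion}

We have shown that any $d$ vertex failures can be processed in $O(d^2)$ time by an oracle of size
$O(mn^\epsilon)$. The cleanest statement one could hope for is a deterministic oracle with the same
time bounds and size $O(m)$. The first two problems below separate our result from it.

\begin{itemize}
\item Can the factor $n^\epsilon$ be removed while keeping $O(d^2)$ update time? For constant $r$
the table $\TE$ answers two-dimensional range emptiness queries in constant time. For general point
sets this is impossible in near-linear space, by the lower bound for predecessor search~\cite{PT06}.
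This limits our method, but it is not a lower bound for connectivity oracles.

\item Can the sampled $B$-sets be chosen deterministically in polynomial time?
Lemma~\ref{lem:exposed} is the only use of randomness in Theorem~\ref{thm:main}, and it shows that
one choice works for all failure sets.

\item Section~\ref{sect:query} saves a logarithmic factor below $d$ in the query time. Can the
update time be brought below $d^2$ in a similar way? Our algorithm would have to avoid reading a
table entry for every pair of active blocks.
\end{itemize}

\begin{thebibliography}{99}\small

\bibitem{ADKF70} V.~L. Arlazarov, E.~A. Dinic, M.~A. Kronrod, and I.~A. Farad\v{z}ev.
On economical construction of the transitive closure of a directed graph.
\emph{Soviet Math. Dokl.} 11, 1970.

\bibitem{BF00} M.~A. Bender and M.~Farach-Colton. The LCA problem revisited. In \emph{LATIN}, 2000.

\bibitem{BF04} M.~A. Bender and M.~Farach-Colton. The level ancestor problem simplified.
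\emph{Theoret. Comput. Sci.} 321, 2004.

\bibitem{BM80} J.~L. Bentley and H.~A. Maurer. Efficient worst-case data structures for range
searching. \emph{Acta Inform.} 13, 1980.

\bibitem{BFSW26} S.~Bhattacharya, E.~Farokhnejad, T.~Saranurak, and H.~Wang. Connectivity oracles
under vertex failures via a simple and fast low-degree Steiner forest decomposition.
arXiv:2609.02388, 2026.

\bibitem{BS19} J.~van den Brand and T.~Saranurak. Sensitive distance and reachability oracles for
large batch updates. In \emph{FOCS}, 2019.

\bibitem{CKRT04} B.~Chazelle, J.~Kilian, R.~Rubinfeld, and A.~Tal. The Bloomier filter: an efficient
data structure for static support lookup tables. In \emph{SODA}, 2004.

\bibitem{CHM92} Z.~J. Czech, G.~Havas, and B.~S. Majewski. An optimal algorithm for generating
minimal perfect hash functions. \emph{Inform. Process. Lett.} 43, 1992.

\bibitem{Dob82} G.~Dobson. Worst-case analysis of greedy heuristics for integer programming with
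nonnegative data. \emph{Math. Oper. Res.} 7, 1982.

\bibitem{DP20} R.~Duan and S.~Pettie. Connectivity oracles for graphs subject to vertex failures.
\emph{SIAM J. Comput.} 49, 2020. arXiv:1607.06865.

\bibitem{HMP01} T.~Hagerup, P.~B. Miltersen, and R.~Pagh. Deterministic dictionaries.
\emph{J. Algorithms} 41, 2001.

\bibitem{HKNS15} M.~Henzinger, S.~Krinninger, D.~Nanongkai, and T.~Saranurak. Unifying and
strengthening hardness for dynamic problems via the online matrix-vector multiplication conjecture.
In \emph{STOC}, 2015.

\bibitem{Kos23} E.~Kosinas. Connectivity queries under vertex failures: not optimal, but practical.
In \emph{ESA}, 2023. arXiv:2305.01756.

\bibitem{LLPSW26} X.~Li, Y.~Long, D.~Pidugu, T.~Saranurak, and B.~Wang. Connectivity oracle under
vertex failures by shortcutting unbreakable decomposition. arXiv:2605.07168, 2026.

\bibitem{LZ09} E.~Liberty and S.~W. Zucker. The mailman algorithm: a note on matrix-vector
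multiplication. \emph{Inform. Process. Lett.} 109, 2009.

\bibitem{LS22} Y.~Long and T.~Saranurak. Near-optimal deterministic vertex-failure connectivity
oracles. In \emph{FOCS}, 2022. arXiv:2205.03930.

\bibitem{LW24} Y.~Long and Y.~Wang. Better decremental and fully dynamic sensitivity oracles for
subgraph connectivity. In \emph{ICALP}, 2024. arXiv:2402.09150.

\bibitem{NI92} H.~Nagamochi and T.~Ibaraki. A linear-time algorithm for finding a sparse
$k$-connected spanning subgraph of a $k$-connected graph. \emph{Algorithmica} 7, 1992.

\bibitem{PT06} M.~P\u{a}tra\c{s}cu and M.~Thorup. Time-space trade-offs for predecessor search.
In \emph{STOC}, 2006.

\bibitem{PSSTV22} M.~Pilipczuk, N.~Schirrmacher, S.~Siebertz, S.~Toru\'nczyk, and A.~Vigny.
Algorithms and data structures for first-order logic with connectivity under vertex failures.
In \emph{ICALP}, 2022. arXiv:2111.03725.

\bibitem{ST83} D.~D. Sleator and R.~E. Tarjan. A data structure for dynamic trees.
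\emph{J. Comput. System Sci.} 26, 1983.

\end{thebibliography}

\end{document}
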